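\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hC}{\overline{\mathcal C}}
\newcommand{\sft}{\mathsf t}
\newcommand{\sfb}{\mathsf b}
\newcommand{\free}{\phi^{\mathrm{free}}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Interfacial wetting in the Potts model]{Interfacial wetting in the Potts model\\ in three and more dimensions}
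\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $q$-state Potts model on $\Z^d$, for $d\geq3$ and large $q$, at its first-order transition, in a cylinder of side-length $n$ whose boundary is red above height $0$ and blue below it. The two ordered phases are predicted to be kept apart by a layer of the disordered phase whose width diverges with $n$. Messager, Miracle-Sol\'e, Ruiz and Shlosman proved in 1991 the identity between surface tensions that this picture calls for, and the layer itself has since been established in dimension two.

We prove that for every $d\geq3$ the layer is present and that its width has order $\log n$. It is confined to heights $O(\log n)$, and in all but a vanishing fraction of the columns its width is at least $(1-o(1))\,\xi\log n$, where $\xi$ is the correlation length of the disordered phase.
\end{abstract}

\maketitle

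\section{Introduction}

Fix $d\geq 3$ and consider the $q$-state Potts model on the box
\[
V=\{-n,\ldots,n\}^{d-1}\times\{-M+\tfrac12,\ldots,M-\tfrac12\}
\]
with Dobrushin boundary conditions. That is, the outer boundary of $V$ is split into a red part $\partial^+$, of positive height, and a blue part $\partial^-$, of negative height, and a coloring of $V$ receives a factor $e^{-\beta}$ for each pair of neighbors with different colors. Our statements hold for all $M\geq M_0(n)$, so $V$ may be thought of as an infinite cylinder. For large $q$ the model has a first-order transition at a point $\beta_c$, where $q$ ordered phases coexist with a disordered one~\cite{KS}. We take $\beta=\beta_c$ throughout.

To locate the phases we use the Edwards--Sokal coupling: each edge whose endpoints have the same color is declared open with probability $1-e^{-\beta}$. Let $\pi$ be the law of the open edges, and let $\cC^+$ and $\cC^-$ be the sets of sites of $V$ joined by open paths to $\partial^+$ and to $\partial^-$. The red phase occupies $\cC^+$ with its holes filled in,
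\[
\hC^+=\{y\in V:\ \text{every lattice path in $V$ from $y$ to $\partial^-$ meets $\cC^+$}\}\,,
\]
and the blue phase occupies the set $\hC^-$ defined symmetrically. What remains is the \emph{disordered layer}, and we measure its width column by column:
\begin{equation}\label{eq:layer}
\cD=V\setminus(\hC^+\cup\hC^-)\,,\qquad w_x=\#\{z:(x,z)\in\cD\}\quad\text{for } x\in\{-n,\ldots,n\}^{d-1}\,.
\end{equation}

At low temperature the two ordered phases meet along a single rigid interface of bounded width~\cite{GG}. At $\beta_c$ one expects \emph{interfacial wetting}: the interface should split into two order--disorder interfaces that repel each other, so that $w_x$ diverges with $n$. Our main result confirms this and determines the order of $w_x$. The relevant length is the correlation length $\xi\in(0,\infty)$ of the disordered phase,
\begin{equation}\label{eq:xi}
\frac1\xi=-\lim_{\ell\to\infty}\frac1\ell\log\free(0\leftrightarrow \ell e_d)\,,
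\end{equation}
where $\free$ is the free random-cluster measure on $\Z^d$ at $\beta_c$.

\begin{theorem}\label{thm:main}
For every $d\geq3$ there exists $q_0$ such that the following holds for all $q\geq q_0$. There is a constant $C_0$, and for every $0<\epsilon<1$ a constant $\delta>0$, such that for all large $n$, with probability at least $1-n^{-\delta}$,
\begin{gather}
\#\big\{x:\ w_x<(1-\epsilon)\,\xi\log n\big\}\leq n^{d-1-\delta}\,,\label{eq:main-lower}\\
\cD\subset\{y:\ |y_d|\leq C_0\log n\}\,.\label{eq:main-upper}
\end{gather}
Moreover, \eqref{eq:main-lower} remains true if $w_x$ is replaced by the largest height of a box contained in $\cD$ whose base is the cube of radius $\sqrt{\log n}$ centered at $x$.
\end{theorem}

In particular, $|\cD|$ has order $n^{d-1}\log n$. The last assertion justifies the name given to $\cD$.

\begin{remark}
Given $\cC^+$ and $\cC^-$, the other edges follow the free random-cluster measure on the complement of the two clusters. Near the center of one of the boxes in Theorem~\ref{thm:main}, this law lies stochastically between the free measure on a large cube and $\free$. Hence the coloring seen from that center converges to the disordered Gibbs state.
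\end{remark}

\begin{remark}
We expect that $w_x=(1+o(1))\,\xi\log n$ for most $x$, but we do not prove the matching upper bound, and our $C_0$ is not optimal. We also do not determine how the width is shared between the two sides of height $0$.
\end{remark}

\begin{remark}
The assumption that $q$ is large enters only through two known results, Theorems~\ref{thm:free} and~\ref{thm:rigid} below, on the disordered phase and on a \emph{single} order--disorder interface. Everything else rests on monotonicity, and Theorem~\ref{thm:main} holds for any $d\geq3$ and $q\geq2$ for which these two statements are valid.
\end{remark}

\subsection{Related work}\label{sec:related}
The appearance of a third phase between two ordered Potts phases was investigated in the 1980s by simulations~\cite{SH} and by approximate calculations~\cite{DS}. Bricmont and Lebowitz~\cite{BL} argued for wetting at large $q$ by means of a low-temperature type expansion. The rigorous work that followed concerned the surface tensions $\tau_{oo}$, between two ordered phases, and $\tau_{od}$, between an ordered phase and the disordered one. The inequality $\tau_{oo}\geq2\tau_{od}$ comes from the correlation inequalities of~\cite{DMMR,Sch}. Messager, Miracle-Sol\'e, Ruiz and Shlosman~\cite{MMRS}, building on~\cite{LMMRS}, proved for large $q$ that $\tau_{oo}=2\tau_{od}$ (Antonov's rule), and that the order--disorder interface is rigid when $d\geq3$. Antonov's rule says that separating the two interfaces is free at surface order. It does not say how far apart they are.

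In dimension two the geometric question has been answered for all $q>4$ by Dober, Glazman and Ott (see~\cite{DGO} and the companion work described there). The layer has width of order $\sqrt n$, and its boundaries converge to Brownian bridges conditioned not to intersect. That analysis is specific to the plane. For $d\geq3$ we know of no earlier proof that the width diverges.

A logarithmic width is what the theory of entropic repulsion for rigid surfaces suggests. That theory was developed by Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF} for height functions, and was made sharp for the solid-on-solid model in~\cite{CLMST}; see~\cite{AGP} for recent work on non-crossing height functions. Among spin systems, Fr\"ohlich and Pfister~\cite{FP} deduced from correlation inequalities that the Ising interface leaves a hard wall. Gheissari and Lubetzky~\cite{GL} found the depth, of order $\log n$, at which a floor starts to repel the 3D Ising interface. Chen, Gheissari and Lubetzky~\cite{CGL} proved logarithmic repulsion from a hard floor for the low-temperature Potts interface. In these spin-system results a single interface faces a fixed plane.

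Our proof is built on the central idea of~\cite{GL}. One bounds the cost of the constraint by lifting the interface, which is paid for only along its perimeter. One then compares this cost with the entropy of the spikes that the constraint forbids, counted at their true exponential rate. Three further ingredients are also borrowed. The bound $R\leq1$ in Lemma~\ref{lem:density} is a random-cluster version of the inequalities in~\cite{DMMR,Sch}. Deducing wetting from the strictness of such an inequality is in the spirit of~\cite{FP}. Bounding a height from above by raising the boundary conditions is as in~\cite{CLMST,CGL}.

\subsection{Proof ideas}\label{sec:ideas}
The two bounds~\eqref{eq:main-lower} and~\eqref{eq:main-upper} are derived from Theorems~\ref{thm:lower} and~\ref{thm:upper}, respectively. Both start from a comparison with a single order--disorder interface.

\subsubsection{An a priori estimate}
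Let $\phi^+$ be the random-cluster measure obtained when the blue boundary is made free. The law of $\cC^+$ under $\pi$ is its law under $\phi^+$, reweighted by an explicit factor $R(\cC^+)\leq1$. This factor plays the part of the indicator that an interface stays above a floor. Its mean is
\begin{equation}\label{eq:Z}
\cZ=\frac{Z_{\mathrm{red,blue}}\;Z_{\mathrm{free,free}}}{Z_{\mathrm{red,free}}\;Z_{\mathrm{free,blue}}}\,,
\end{equation}
where the subscripts of each Potts partition function give the conditions on $\partial^+$ and $\partial^-$. Lifting the red boundary by $O(\log n)$ yields the following quantitative form of Antonov's rule.

\begin{proposition}\label{prop:Z}
Let $d\geq3$ and $q\geq q_0$. There is a constant $C$ such that for all large $n$,
\[
\exp(-Cn^{d-2}\log n)\leq\cZ\leq1\,.
\]
\end{proposition}

It follows that $-\log R(\cC^+)$ has mean $O(n^{d-2}\log n)$ under $\pi$.

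\subsubsection{Idea of proof of~\eqref{eq:main-lower}}
Suppose that the two clusters are within distance $h$ of each other in a positive fraction of the columns. In each such column $\cC^+$ sends a spike across the gap with probability about $e^{-h/\xi}$, which produces about $n^{d-1}e^{-h/\xi}$ contacts with $\cC^-$. If each contact adds $n^{-o(1)}$ to $-\log R$, then the a priori estimate forces $h\geq(1-o(1))\,\xi\log n$.

The difficulty is that our floor is random and yields to pressure, and that the interaction carried by the disordered phase is attractive. So we must show that a contact really has a cost. We write $-\log R(\cC^+)$ as a sum of nonnegative terms, one for each edge touching $\cC^+$, each measuring the influence of the blue boundary on that edge. Nonnegativity lets us discard every term that we cannot estimate.

The blue boundary has almost no influence near a thin strand of $\cC^-$, since such a strand looks like a cluster of the disordered phase. We therefore count only contacts with \emph{thick} parts of $\cC^-$, where many disjoint paths cross an annulus of size $K=\eta\log n$. Thickness has superpolynomially small probability in the disordered phase, so it certifies that the influence is present somewhere in the annulus. A Harnack-type inequality then carries the influence to the contact, losing a factor $e^{-CK}$. Finally, thin parts of $\cC^-$ are rare, because closing a few edges turns them into long clusters of the disordered phase.

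\subsubsection{Idea of proof of~\eqref{eq:main-upper}}
Conditionally on the two clusters being disjoint, $\cC^+$ is positively associated. Hence lifting the red boundary can only make it smaller. After a lift by a large multiple of $\log n$, the factor $R$ is close to $1$ with high probability, and the rigidity of a single interface applies.

\subsection{Outline of paper}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:basic} introduces $R$ and proves Proposition~\ref{prop:Z}. Section~\ref{sec:lower} shows that the two clusters are rarely close. Section~\ref{sec:upper} confines the layer and completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Sites are points $y=(\bar y,y_d)$ of $\Z^{d-1}\times(\Z+\frac12)$, which we identify with the lattice $\Z^d$, and $y_d$ is the \emph{height} of $y$. Distances are in the $\ell^\infty$ norm, and $B_r(y)$ is the ball of radius $r$ about $y$, viewed also as an induced subgraph. We write $G-S$ for the graph $G$ with the vertices of $S$ deleted. Constants $c,C>0$ depend only on $d$ and $q$ and may change from line to line. Constants implicit in $O(\cdot)$ may also depend on other fixed parameters, such as $\epsilon$. We always assume that $n$ is large and $M\geq n$.

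\subsection{The random-cluster representation}
Let $v=e^{\beta_c}-1$. For a finite graph $G$, the measure $\phi_G$ gives a set $\omega$ of open edges probability $v^{|\omega|}q^{\kappa(\omega)}/Z(G)$, where $\kappa(\omega)$ is the number of clusters. We use the following standard facts~\cite[Chapters 3--4]{Gri}.
\begin{itemize}
\item[(P1)] The measure $\phi_G$ is positively associated (FKG). It remains so after conditioning on the states of any set of edges, and the conditional law is stochastically increasing in these states.
\item[(P2)] If $G$ is a subgraph of $G'$, then $\phi_G$ is $\phi_{G'}$ conditioned on all other edges being closed, and so $\phi_G\preceq\phi_{G'}$. As $G$ increases to $\Z^d$, the measures $\phi_G$ increase to $\free$.
\item[(P3)] Given all other edges, an edge is open with probability between $\frac v{v+q}$ and $\frac v{v+1}$.
\item[(P4)] Given that the cluster of some vertex has vertex set $S$, the edges of $G-S$ have law $\phi_{G-S}$.
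\end{itemize}
The limit in~\eqref{eq:xi} exists by (P1) and subadditivity.

Let $G^0$ be the graph induced on $V$. Form $G^+$ by adding the edges between $V$ and $\partial^+$ and merging $\partial^+$ into one vertex $\sft$. Form $G^-$ in the same way from $\partial^-$, merged into a vertex $\sfb$, and form $G^{\pm}$ by doing both. We abbreviate $\phi^0=\phi_{G^0}$, $\phi^+=\phi_{G^+}$ and $\phi^-=\phi_{G^-}$. The Edwards--Sokal coupling gives
\[
\pi=\phi_{G^\pm}(\,\cdot\mid\sft\not\leftrightarrow\sfb)\,.
\]
Under any of these measures, $\cC^+$ and $\cC^-$ denote the clusters of $\sft$ and $\sfb$. When we condition on a cluster, or call a function of it monotone, its open edges are regarded as part of it. By (P4), under $\pi$ the edges outside the revealed clusters have law
\begin{equation}\label{eq:markov}
\phi_{G^--\cC^+}\ \text{ given }\cC^+,\qquad \phi_{G^+-\cC^-}\ \text{ given }\cC^-,\qquad \phi_{G^0-\cC^+-\cC^-}\ \text{ given both.}
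\end{equation}
We also need a special case of an inequality of van den Berg, H\"aggstr\"om and Kahn, valid for all $q\geq1$.

\begin{theorem}[\cite{BHK}]\label{thm:BHK}
Any two decreasing functions of $\cC^+$ are nonnegatively correlated under $\pi$.
\end{theorem}

\subsection{The disordered phase and the order--disorder interface}
The first large-$q$ input is the Peierls estimate for the external contours of the disordered phase. A cluster of radius $r$ is enclosed by a contour of size at least $cr$, and a cluster with $s$ sites by one of size at least $cs^{(d-1)/d}$. We use the estimate in the resulting form.

\begin{theorem}[{\cite{LMMRS}; see also \cite[\S7.5]{Gri}}]\label{thm:free}
For $q\geq q_0(d)$, the cluster $\cC_0$ of the origin satisfies, for all $r,s\geq1$,
\[
\free(\cC_0\text{ reaches distance }r)\leq Ce^{-cr}\,,\qquad \free(|\cC_0|\geq s)\leq C\exp(-cs^{(d-1)/d})\,.
\]
\end{theorem}

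By (P2), both bounds also hold under $\phi_G$ for every finite subgraph $G$ of the lattice.

The second input is the rigidity of the order--disorder interface, proved in~\cite{MMRS} by Dobrushin's method~\cite{Dob}. A site $y$ can lie on the wrong side of the interface only if the walls surrounding its column have total excess area of order at least $|y_d|$. The Peierls bound on walls therefore gives exponential tails, and this is the form that we use.

\begin{theorem}[\cite{MMRS}]\label{thm:rigid}
For $d\geq3$ and $q\geq q_0(d)$ there are $c_0,C>0$ such that, for every $n$ and every site $y$,
\[
\phi^+(y\in\cC^+)\leq Ce^{-c_0|y_d|}\quad\text{if }y_d<0\,,\qquad\quad
\phi^+(y\notin\hC^+)\leq Ce^{-c_0y_d}\quad\text{if }y_d>0\,,
\]
provided that the top and bottom faces of the box are sufficiently far from height $0$.
\end{theorem}

The mirror image of this statement holds for $\phi^-$. We apply it only to sites of height $O(\log n)$, and this determines $M_0(n)$.

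\subsection{The filled clusters}
\begin{observation}\label{obs:filled}
Suppose that $\sft\not\leftrightarrow\sfb$. Then the following hold.
\begin{enumerate}
\item[(a)] The sets $\hC^+$ and $\hC^-$ are disjoint.
\item[(b)] A site of $\hC^+$ with a neighbor in $V\setminus\hC^+$ belongs to $\cC^+$, and likewise for $\hC^-$.
\item[(c)] A connected subset of $V$ that avoids both clusters and is adjacent to both is contained in $\cD$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (b) is immediate from the definition. Every site of $\cC^-$ is joined to $\partial^-$ by a path that avoids $\cC^+$. So a site that is joined to $\cC^-\cup\partial^-$ by a path avoiding $\cC^+$ lies outside $\hC^+$, and the same holds with the signs exchanged. This gives (c). For (a), follow any path from a given site until it first meets one of the clusters or the boundary.
\end{proof}

\section{Basic bounds using the order--disorder measure}\label{sec:basic}

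In this section we express $\pi$ in terms of $\phi^+$ and prove Proposition~\ref{prop:Z}.

\subsection{The weight of the red cluster}
For $S\subset V$, let $\mathsf E_S$ be the event that all edges with an endpoint in $S$ are closed, and define
\begin{equation}\label{eq:R}
R(S)=\frac{\phi^-(\mathsf E_S)}{\phi^0(\mathsf E_S)}=\frac{Z(G^--S)}{Z(G^0-S)}\cdot\frac{Z(G^0)}{Z(G^-)}\,.
\end{equation}
We write $R(\cC^+)$ for the value of $R$ at the set of sites of $\cC^+$.

\begin{lemma}\label{lem:density}
The law of $\cC^+$ under $\pi$ has density $R(\cC^+)/\cZ$ with respect to its law under $\phi^+$, where $\cZ$ is given by~\eqref{eq:Z}. Furthermore, for every $S\subset V$,
\begin{equation}\label{eq:R-bounds}
\phi^-(\cC^-\cap S=\emptyset)\leq R(S)\leq1\,.
\end{equation}
\end{lemma}

\begin{proof}
Fix a possible value of $\cC^+$, with set of sites $S$ and with $s$ open edges. The configurations on $G^+$ that produce it have total weight $qv^sZ(G^0-S)$. The configurations on $G^\pm$ that produce it have total weight $qv^sZ(G^--S)$. By~\eqref{eq:R}, the density is thus proportional to $R$, and its normalization is
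\[
\phi^+[R(\cC^+)]=\frac{Z(G^\pm)\,\phi_{G^\pm}(\sft\not\leftrightarrow\sfb)\,Z(G^0)}{Z(G^+)\,Z(G^-)}\,.
\]
This equals~\eqref{eq:Z}, since the factors relating Potts and random-cluster partition functions cancel.

The upper bound in~\eqref{eq:R-bounds} follows from (P2), as $\mathsf E_S$ is decreasing. For the lower bound, condition under $\phi^-$ on a value of $\cC^-$ that avoids $S$. The edges from $S$ to $\cC^-$ and to $\sfb$ are then closed. The other edges touching $S$ belong to $G^0-\cC^-$, so by (P4) and (P2) they are all closed with conditional probability at least $\phi^0(\mathsf E_S)$.
\end{proof}

\subsection{Lifting the red boundary}
With $c_0$ from Theorem~\ref{thm:rigid}, let
\begin{equation}\label{eq:k}
k=2\big\lceil (d+1)c_0^{-1}\log n\big\rceil\,.
\end{equation}
Let $\mathsf L$ be the event that all edges joining $\sft$ to sites of height less than $k$ are closed. It is a decreasing function of $\cC^+$. By (P2), the measure $\widehat\phi^+=\phi^+(\,\cdot\mid\mathsf L)$ is the order--disorder measure translated upward by $k$, so Theorem~\ref{thm:rigid} applies to it.

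\begin{lemma}\label{lem:lift}
We have $\phi^+(\mathsf L)\geq\exp(-Ckn^{d-2})$ and $\widehat\phi^+[R(\cC^+)]\geq\frac12$.
\end{lemma}

\begin{proof}
The event $\mathsf L$ involves at most $Ckn^{d-2}$ edges, so the first bound follows from (P3).

Under $\widehat\phi^+$, if $\cC^+$ has a site below height $k/2$ then it has one at height $(k-1)/2$. By Theorem~\ref{thm:rigid} and a union bound, this has probability at most $Cn^{d-1}e^{-c_0k/2}\leq Cn^{-2}$. Similarly, under $\phi^-$ the cluster $\cC^-$ has a site above height $k/2$ with probability at most $Cn^{-2}$. The lower bound in~\eqref{eq:R-bounds} now gives $\widehat\phi^+[R(\cC^+)]\geq(1-Cn^{-2})^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
By Lemma~\ref{lem:density} we have $\phi^+(\mathsf L)\,\widehat\phi^+[R(\cC^+)]\leq\phi^+[R(\cC^+)]=\cZ\leq1$. Now apply Lemma~\ref{lem:lift}.
\end{proof}

\begin{corollary}\label{cor:budget}
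We have $\pi[-\log R(\cC^+)]\leq Cn^{d-2}\log n$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:density} gives $\pi[1/R(\cC^+)]=1/\cZ$. Apply Jensen's inequality and Proposition~\ref{prop:Z}.
\end{proof}

\section{Bounding the width of the layer from below}\label{sec:lower}

Fix $0<\epsilon<1$ and $a>0$, and put $h=(1-\epsilon)\,\xi\log n$. Call a pair of sites $(y^+,y^-)$ of $V$ \emph{near} if
\[
|y^+_d|,\,|y^-_d|\leq a\log n\,,\qquad |\bar y^+-\bar y^-|\leq2\sqrt{\log n}\,,\qquad |y^+_d-y^-_d|\leq h+1\,.
\]
The bound~\eqref{eq:main-lower} will follow from the next estimate.

\begin{theorem}\label{thm:lower}
There exists $\delta_1>0$ such that for all large $n$,
\[
\sum_{(y^+,y^-)\text{ near}}\pi\big(y^+\in\cC^+,\ y^-\in\cC^-\big)\leq n^{d-1-\delta_1}\,.
\]
\end{theorem}

The proof distinguishes between thick and thin parts of $\cC^-$. For a constant $\eta>0$ to be chosen later, let
\[
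K=\lfloor\eta\log n\rfloor\,,\qquad j=\lceil K/\log^2K\rceil\,,\qquad U=\{u:\ |\bar u|\leq n-5K,\ |u_d|\leq a\log n\}\,.
\]

\begin{definition}
A \emph{crossing at $y$} is a path that starts in $B_K(y)$, lies outside $B_K(y)$ after its first site, and ends at its first visit to distance $2K$ from $y$. Let $\mathsf H_y$ be the event that there are $j$ edge-disjoint open crossings at $y$. We say that $y$ is \emph{thick} if there are $j$ edge-disjoint crossings at $y$ made of open edges of $\cC^-$. Let $\mathsf N_u$ be the event that $B_K(u)$ contains a thick site.
\end{definition}

We need two lemmas. The first says that almost all of $\cC^-$ is thick. The second, which is the heart of the proof, says that $\cC^+$ seldom approaches a thick site.

\begin{lemma}\label{lem:thin}
For every fixed $\eta>0$, all large $n$, and every $y$ with $B_{2K+1}(y)\subset V$,
\[
\pi\big(y\in\cC^-,\ y\text{ is not thick}\big)\leq e^{-cK}\,.
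\]
\end{lemma}

\begin{lemma}\label{lem:contacts}
There exists $C_1=C_1(d,q)$ such that for every fixed $\eta>0$ and all large $n$,
\[
\sum_{u\in U}\pi\big(u\in\cC^+,\ \mathsf N_u\big)\leq n^{d-2+C_1\eta}\,.
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:lower} modulo Lemmas~\ref{lem:thin} and~\ref{lem:contacts}}
Take $\eta=\epsilon/(4C_1)$. By~\eqref{eq:xi} and (P2), there are integers $m\geq\ell\geq1$, not depending on $n$, such that
\begin{equation}\label{eq:step}
\phi_{B_m(y)}(y\leftrightarrow y\pm\ell e_d)\geq e^{-(1+\epsilon/4)\ell/\xi}\,.
\end{equation}
Only $n^{d-2}(\log n)^{O(1)}$ near pairs have a site outside $U$, and we bound their terms by $1$.

Fix a near pair with both sites in $U$. Choose a chain $y^+=u_0,u_1,\ldots,u_r=y^-$ along which every coordinate is monotone, made of at most $(h+1)/\ell$ vertical steps of length $\ell$ and $O(\sqrt{\log n})$ nearest-neighbor steps. The chain lies in $U$, and $r=O(\log n)$.

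Let $\mathsf T$ be the event that $y^-\in\cC^-$ and that every site of $\cC^-$ in $\bigcup_iB_m(u_i)$ is thick. This event is determined by $\cC^-$. By Lemma~\ref{lem:thin},
\begin{equation}\label{eq:not-T}
\pi\big(y^-\in\cC^-,\ \mathsf T^c\big)\leq O(\log n)\,e^{-cK}\,.
\end{equation}

Condition on a value of $\cC^-$ for which $\mathsf T$ holds, and let $I$ be the least index such that $B_m(u_I)$ meets $\cC^-$. This index exists because $u_r\in\cC^-$. Since $m\leq K$, the event $\mathsf N_{u_I}$ holds.

By~\eqref{eq:markov}, the remaining edges have law $\phi_{G^+-\cC^-}$, and this graph contains $B_m(u_i)$ for every $i<I$. Thus, for $i<I$, the conditional probability that $u_i\leftrightarrow u_{i+1}$ is at least the right-hand side of~\eqref{eq:step} for a long step, by (P2), and at least $v/(v+q)$ for a nearest-neighbor step, by (P3). These events are increasing, and together with $\{y^+\in\cC^+\}$ they imply $\{u_I\in\cC^+\}$. The FKG inequality gives
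\[
\pi(u_I\in\cC^+\mid\cC^-)\geq e^{-(1+\epsilon/4)h/\xi-O(\sqrt{\log n})}\,\pi(y^+\in\cC^+\mid\cC^-)\geq n^{-1+\epsilon/2}\,\pi(y^+\in\cC^+\mid\cC^-)\,,
\]
where we used $(1+\epsilon/4)(1-\epsilon)<1-3\epsilon/4$. Averaging over $\cC^-$,
\begin{equation}\label{eq:T}
\pi\big(y^+\in\cC^+,\ \mathsf T\big)\leq n^{1-\epsilon/2}\sum_{i=0}^r\pi\big(u_i\in\cC^+,\ \mathsf N_{u_i}\big)\,.
\end{equation}

There are $n^{d-1}(\log n)^{O(1)}$ near pairs, and each site lies on the chains of at most $(\log n)^{O(1)}$ of them. Summing~\eqref{eq:not-T} and~\eqref{eq:T} over the pairs and applying Lemma~\ref{lem:contacts}, we bound the sum in the theorem by
\[
(\log n)^{O(1)}\big(n^{d-2}+n^{d-1-c\eta}+n^{1-\epsilon/2}\,n^{d-2+\epsilon/4}\big)\,.
\]
This is at most $n^{d-1-\delta_1}$ for a suitable $\delta_1>0$. \qed

\subsection{Proof of Lemma~\ref{lem:thin}}
Let $\omega$ be a configuration in which $y\in\cC^-$ and $y$ is not thick. By Menger's theorem, there is a set $F$ of fewer than $j$ edges of $\cC^-$ that meets every crossing at $y$ made of edges of $\cC^-$. We may take these edges in $B_{2K}(y)$, with none of them inside $B_K(y)$. Let $\omega'$ be obtained from $\omega$ by closing $F$.

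In $\omega'$ we still have $\sft\not\leftrightarrow\sfb$. The cluster of $y$ still reaches distance $K$ from $y$, as no edge inside $B_K(y)$ was closed. It does not reach distance $2K$, so it contains neither $\sft$ nor $\sfb$. Hence $\omega'$ belongs to the event
\[
\mathsf A=\{y\notin\cC^+\cup\cC^-,\text{ and the cluster of $y$ reaches distance $K$}\}\,.
\]
Conditioning on both clusters and using~\eqref{eq:markov} and Theorem~\ref{thm:free}, we get $\pi(\mathsf A)\leq Ce^{-cK}$.

Closing an edge multiplies the weight of a configuration by $1/v$ or by $q/v$, so $\pi(\omega)\leq(1+v)^j\,\pi(\omega')$. Moreover, $\omega$ is determined by $\omega'$ and $F$, and there are at most $(CK^d)^j$ choices of $F$. The probability in the lemma is therefore at most $(CK^d)^je^{-cK}$. Since $j\log K=o(K)$, this is at most $e^{-cK/2}$ for large $n$. \qed

\subsection{Proof of Lemma~\ref{lem:contacts}}
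Let $\mathsf H_u^*=\bigcup_{y\in B_K(u)}\mathsf H_y$. This is an increasing event that depends only on the edges of $B_{3K}(u)$. We first check that it is negligible in the disordered phase.

\begin{claim}\label{clm:negligible}
For all large $n$, every subgraph $G$ of $G^0$ and every $u\in U$, we have $\phi_G(\mathsf H^*_u)\leq n^{-d}$.
\end{claim}

\begin{proof}
Let $s=\lceil\log K\rceil$, and suppose that $\mathsf H_y$ holds. Each of the $j$ crossings has at least $K$ edges. So one of the following occurs:
\begin{enumerate}
\item[(i)] there are $s$ sites of $B_K(y)$ in distinct clusters, each reaching distance $K$ from its site;
\item[(ii)] some cluster meeting $B_K(y)$ has at least $jK/s$ edges, and hence at least $cK^2/\log^3K$ sites.
\end{enumerate}
For (i), fix the sites and reveal their clusters one at a time. By (P4) and Theorem~\ref{thm:free}, the probability of (i) is at most $(CK^de^{-cK})^s$. As $(d-1)/d\geq2/3$, the same theorem bounds the probability of (ii) by $CK^d\exp(-cK^{4/3}/\log^2K)$. For large $K$ both bounds are at most $e^{-cK\log K}$, which decays faster than any power of $n$. A union bound over $y$ completes the proof.
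\end{proof}

Next we show that the influence of the blue boundary cannot vary too quickly from one edge to another. Given a subgraph $G$ of $G^0$ with vertex set $V$, let $G'$ be $G$ together with $\sfb$ and all the edges of $G^-$ at $\sfb$. For an edge $e$ of $G$, define
\[
\Delta_G(e)=\phi_{G'}(e\text{ is open})-\phi_G(e\text{ is open})\,,
\]
which is nonnegative by (P2).

\begin{claim}\label{clm:harnack}
If $G$ contains $B_{3K}(u)$, then every edge $e$ of $B_{3K}(u)$ satisfies
\[
\Delta_G(e)\geq e^{-CK}\big(\phi_{G'}(\mathsf H^*_u)-\phi_G(\mathsf H^*_u)\big)\,.
\]
\end{claim}

\begin{proof}
All covariances below are under $\phi_G$, and $\omega_e$ is the indicator that $e$ is open. The marginal of $\phi_{G'}$ on the edges of $G$ has a density $W$ with respect to $\phi_G$, where
\[
W(\omega)\ \propto\ \sum_\zeta v^{|\zeta|}q^{\kappa(\omega\cup\zeta)-\kappa(\omega)}
\]
and $\zeta$ ranges over the sets of edges at $\sfb$. Adding an edge to $\omega$ lowers $\kappa(\omega)$ at least as much as it lowers $\kappa(\omega\cup\zeta)$, so $W$ is increasing. Also, $\Delta_G(e)=\Cov(W,\omega_e)$.

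Let $e$ and $f$ be distinct edges of a plaquette of $B_{3K}(u)$. Given $\omega_f$, the covariance of $W$ and $\omega_e$ is nonnegative by (P1). Conditional expectations given $\omega_f$ are affine functions of $\omega_f$, so the law of total covariance yields
\begin{equation}\label{eq:cov}
\Delta_G(e)\geq\frac{\Cov(W,\omega_f)\,\Cov(\omega_e,\omega_f)}{\Var(\omega_f)}\geq\Delta_G(f)\,\Cov(\omega_e,\omega_f)\,.
\end{equation}

To bound $\Cov(\omega_e,\omega_f)$ from below, condition on all edges other than $e$ and $f$. By (P1), the conditional means of $\omega_e$ and $\omega_f$ are increasing functions, and hence are nonnegatively correlated. The conditional covariance is also nonnegative. By (P3), with probability at least $c$ the other two edges of the plaquette are open and all remaining edges touching it are closed. On that event, the values $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$ of $(\omega_e,\omega_f)$ have weights proportional to $q^2$, $vq$, $vq$, $v^2q$. Since $q>1$, the conditional covariance is then a positive constant. Thus $\Cov(\omega_e,\omega_f)\geq c$, and~\eqref{eq:cov} gives $\Delta_G(e)\geq c\,\Delta_G(f)$.

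Any two edges of $B_{3K}(u)$ are linked by a sequence of at most $CK$ edges in which consecutive edges share a plaquette of $B_{3K}(u)$. Therefore $\Delta_G(e)\geq e^{-CK}\Delta_G(f)$ for all edges $e,f$ of this ball.

Finally, couple $\phi_G$ and $\phi_{G'}$ monotonically. The two configurations can differ as to $\mathsf H^*_u$ only if they differ at an edge of $B_{3K}(u)$. Hence $\phi_{G'}(\mathsf H^*_u)-\phi_G(\mathsf H^*_u)\leq\sum_f\Delta_G(f)$, where the sum is over the at most $CK^d$ edges of the ball. The claim follows.
\end{proof}

We can now bound $R$. Fix $S\subset V$, and split $U$ into at most $(10K)^d$ classes according to the coordinates modulo $10K$. Let $u_1,\ldots,u_r$ be the sites of $S$ in one class, let $e_i$ be the edge from $u_i$ to the site above it, and let $G_i$ be $G^0$ with the edges $e_1,\ldots,e_{i-1}$ removed.

In~\eqref{eq:R}, impose the event $\mathsf E_S$ by closing $e_1,\ldots,e_r$ in turn and then closing all other edges that touch $S$. By (P2), the last stage contributes a ratio of at most $1$. Therefore
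\[
R(S)\leq\prod_{i=1}^r\frac{\phi_{G_i'}(e_i\text{ is closed})}{\phi_{G_i}(e_i\text{ is closed})}\leq\prod_{i=1}^r\big(1-\Delta_{G_i}(e_i)\big)\leq\exp\Big(-\sum_{i=1}^r\Delta_{G_i}(e_i)\Big)\,.
\]
The graph $G_i$ contains $B_{3K}(u_i)$, because the sites of a class are at distance at least $10K$ from each other. Also, $G^--S$ is a subgraph of $G'_i$, so $\phi_{G_i'}(\mathsf H^*_{u_i})\geq\phi_{G^--S}(\mathsf H^*_{u_i})$ by (P2). Claims~\ref{clm:negligible} and~\ref{clm:harnack} thus give
\[
\Delta_{G_i}(e_i)\geq e^{-CK}\big(\phi_{G^--S}(\mathsf H^*_{u_i})-n^{-d}\big)\,.
\]
Summing over $i$ and over the classes, and using $|U|\leq n^d$, we arrive at
\begin{equation}\label{eq:strict}
\sum_{u\in S\cap U}\phi_{G^--S}(\mathsf H^*_u)\leq 1+(10K)^de^{CK}\big(-\log R(S)\big)\qquad\text{for every }S\subset V\,.
\end{equation}

The event $\mathsf N_u$ implies that $\mathsf H_u^*$ occurs using only edges of $G^--\cC^+$. By~\eqref{eq:markov}, it follows that $\pi(\mathsf N_u\mid\cC^+)\leq\phi_{G^--\cC^+}(\mathsf H^*_u)$. Take $S$ in~\eqref{eq:strict} to be the set of sites of $\cC^+$, and take expectations under $\pi$. By Corollary~\ref{cor:budget},
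\[
\sum_{u\in U}\pi\big(u\in\cC^+,\ \mathsf N_u\big)\leq1+C(10K)^de^{CK}n^{d-2}\log n\,.
\]
As $K\leq\eta\log n$ and $C$ does not depend on $\eta$, the lemma follows. \qed

\section{Bounding the width of the layer from above}\label{sec:upper}

Recall the lift $k=O(\log n)$ from~\eqref{eq:k}. The bound~\eqref{eq:main-upper} is contained in the following statement.

\begin{theorem}\label{thm:upper}
With $\pi$-probability at least $1-Cn^{-2}$, every site above height $2k$ belongs to $\hC^+$ and every site below height $-2k$ belongs to $\hC^-$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:upper}}
By symmetry it suffices to treat $\hC^+$. Let $\mathsf B$ be the event that some site above height $2k$ lies outside $\hC^+$. Both $\mathsf B$ and $\mathsf L$ are decreasing functions of $\cC^+$. By Theorem~\ref{thm:BHK} and Lemmas~\ref{lem:density} and~\ref{lem:lift},
\[
\pi(\mathsf B)\leq\pi(\mathsf B\mid\mathsf L)=\frac{\widehat\phi^+[R(\cC^+)\mathbf 1_{\mathsf B}]}{\widehat\phi^+[R(\cC^+)]}\leq2\,\widehat\phi^+(\mathsf B)\,.
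\]
On $\mathsf B$, some site at height $2k+\frac12$ is joined to $\partial^-$ by a path that avoids $\cC^+$. Under $\widehat\phi^+$, the set $\partial^-$ is part of the free boundary, which ends at height $k$. So Theorem~\ref{thm:rigid} and a union bound give $\widehat\phi^+(\mathsf B)\leq Cn^{d-1}e^{-c_0k}\leq Cn^{-2}$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Work on the event of Theorem~\ref{thm:upper}. It gives~\eqref{eq:main-upper} for any constant $C_0$ such that $C_0\log n\geq2k$ for large $n$. It also has two consequences, by Observation~\ref{obs:filled}(a) and (b):
\begin{itemize}
\item $\cC^+$ has no site below height $-2k$, and $\cC^-$ has no site above height $2k$;
\item every column contains a site of each of the two clusters.
\end{itemize}

Apply Theorem~\ref{thm:lower} with $a=C_0+\xi+1$. By Markov's inequality, except with probability $n^{-\delta_1/2}$, at most $n^{d-1-\delta_1/2}$ near pairs have $y^+\in\cC^+$ and $y^-\in\cC^-$.

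Let $T_x=\{y:|\bar y-x|\leq\sqrt{\log n}\}$ be the tube about the column $x$. Call $x$ \emph{exceptional} if $T_x$ contains such a pair or meets the lateral boundary of $V$. The number of exceptional columns is then at most $(n^{d-1-\delta_1/2}+n^{d-2})(\log n)^{O(1)}$.

Suppose that $x$ is not exceptional, and choose $y^+\in\cC^+\cap T_x$ and $y^-\in\cC^-\cap T_x$ that minimize $|y_d^+-y_d^-|$. If this minimum were at most $h+1$, then both heights would be at most $2k+h+1\leq a\log n$ in absolute value, and the pair would be near. So the minimum exceeds $h+1$.

The part of $T_x$ strictly between these two heights is a box with more than $h$ layers. It avoids both clusters by minimality, and it is adjacent to $y^+$ and to $y^-$. By Observation~\ref{obs:filled}(c) it is contained in $\cD$. This proves~\eqref{eq:main-lower} and the last assertion of the theorem, with $\delta=\frac13\min(\delta_1,1)$. \qed

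\end{document}
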